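\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\bbC}{\mathbb C}\newcommand{\bbZ}{\mathbb Z}\newcommand{\bbR}{\mathbb R}
\newcommand{\bbN}{\mathbb N}\newcommand{\bbP}{\mathbb P}\newcommand{\bbL}{\mathbb L}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cD}{\mathcal D}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}\newcommand{\cO}{\mathcal O}\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}\newcommand{\fm}{\mathfrak m}\newcommand{\sB}{\mathsf B}
\newcommand{\rd}{\mathrm d}\newcommand{\NE}{\mathrm{NE}}\newcommand{\Mir}{\mathrm{Mir}}
\newcommand{\one}{\mathbf 1}\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
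\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title{Mirror symmetry for torus actions of complexity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Landau--Ginzburg mirror for every smooth, rational, semi-projective variety with a torus action of complexity one, and we prove that its Gauss--Manin system is the big equivariant quantum $D$-module. No positivity is assumed. The isomorphism holds on the whole cohomology, without inverting the equivariant parameters. For Fano varieties it is algebraic, and yields a Batyrev-type presentation of quantum cohomology. The same results hold in any complexity for general arrangement varieties.
\end{abstract}
\maketitle

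\section{Introduction}

Let $X$ be a smooth, rational, semi-projective variety with an effective action of a torus $T$ of dimension $\dim X-1$. Such an action is said to have \emph{complexity one}. Examples are the minimal resolutions of du~Val singularities, smooth projective rational $\bbC^\times$-surfaces, projectivisations of rank two equivariant bundles on projective toric manifolds, and all their blow-ups in smooth invariant centres.

The variety $X$ contains an open set $T\times(\bbP^1\setminus\{p_1,\dots,p_r\})$ with $r\ge3$. A boundary divisor $D$ determines a cocharacter $n_D$ of $T$. It either dominates $\bbP^1$, in which case we put $l_D=0$, or lies over a point $p_{i(D)}$ with some multiplicity $l_D>0$. We shall compare two modules with flat connection attached to these data.

\begin{itemize}
\item The genus zero equivariant Gromov--Witten invariants of $X$ define the \emph{quantum $D$-module}. This is the trivial bundle with fibre $H_T^*(X)[z]$ over $H_T^*(X)$, equipped with the Dubrovin connection.
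\item Let $T^\vee$ be the dual torus, with coordinates $\zeta$, and set
\begin{equation}\label{eq:intro}
\cY=T^\vee\times\{x_1\cdots x_r=w_1\cdots w_{r-2}\},\qquad
W=\sum_D q_D\,\zeta^{n_D}x_{i(D)}^{l_D}-\sum_{k=1}^{r-2}w_k ,
\end{equation}
where the $q_D$ are K\"ahler parameters. The \emph{Gauss--Manin system} $\cG$ consists of the classes of regular volume forms on $\cY$ in the twisted de~Rham cohomology of its dense torus. Big quantum cohomology will correspond to a deformation of $W$ by explicit monomials.
\end{itemize}
When $r=3$ we have $\cY=T^\vee\times\bbC^3$, and the last sum in \eqref{eq:intro} is the single term $x_1x_2x_3$. This is the familiar mirror of the pair of pants \cite{AAEKO}.

\subsection{Mirror symmetry beyond the toric case}
For actions of complexity zero, that is for toric varieties, the Landau--Ginzburg mirror goes back to Givental \cite{Giv98} and Hori--Vafa \cite{HV}. Its Gauss--Manin system was identified with the big equivariant quantum $D$-module, without positivity assumptions, by Iritani \cite{Iri17} and by Coates--Corti--Iritani--Tseng \cite{CCIT}.

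The du~Val resolutions of types D and E are among the simplest varieties that these theorems do not reach. Brini, Ma and Strachan \cite{BMS} found mirrors for them by proving that their quantum cohomology is Dubrovin-dual to an extended affine Weyl Frobenius manifold. Their argument rests on the closed formula of \cite{BG} for the Gromov--Witten potential and, in type E, on a computer calculation. Type D has since been studied in higher genus \cite{BM,FL}. These surfaces have complexity one, which raises the question of whether the toric theorem extends to that whole class.

A variety of complexity one is a complete intersection in a toric orbifold \cite{HS,HHW}. For weak Fano complete intersections of nef divisors in toric manifolds, the ambient part of the small quantum $D$-module was described by Mann--Mignon \cite{MM} and Reichelt--Sevenheck \cite{RS}. Here, however, the equations are not generic, their common degree need not be nef, and the cohomology of $X$ need not come from the ambient space. The quasimap theorems of Zhou \cite{Zhou} and Webb \cite{Webb} (see also \cite{CFK,Wang}) do apply. They provide one hypergeometric series on Givental's cone, which will be our only enumerative input.

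\subsection{Main results}

\begin{thm*}[=Theorems \ref{thm:main} and \ref{thm:fano}]
Let $X$ be a smooth, rational, semi-projective variety of complexity one.
\begin{enumerate}
\item After an explicit mirror map, the completed Gauss--Manin system $\cG$ is isomorphic to the big equivariant quantum $D$-module of $X$.
\item If $X$ is Fano, the small quantum $D$-module is the algebraic Gauss--Manin system of \eqref{eq:intro}, up to adding to $W$ a function of the K\"ahler parameters. If moreover $r=3$, the small quantum cohomology of $X$ is the Jacobian ring of $W$ on $T^\vee\times\bbC^3$.
\end{enumerate}
\end{thm*}

We prove this for the larger class of \emph{general arrangement varieties} of \cite{HHW}, in which the pointed line is replaced by $\bbP^c$ with $r$ general hyperplanes. The theorem recovers the flat coordinates, the product and the fundamental solution of quantum cohomology from the mirror. We do not prove a residue formula for the Poincar\'e pairing, which is constant in those coordinates.

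The main point is to bound the size of $\cG$. The full twisted de~Rham cohomology of the torus is too large, and the monomials of $W$ need not generate the functions on $\cY$. We enlarge the regular forms to a class of forms with controlled poles, on which the Jacobian relations can be divided by $w_k$. In the classical limit, these divided relations turn into the rational equivalences between the strata of $X$. This bounds $\cG$ from above by $H_T^*(X)$. Hypergeometric series of the kind used in \cite{BH,Iri17} give the opposite bound.

For a du~Val resolution, $W$ is the product of the coordinate $\zeta$ with a polynomial $f(x_1,x_2,x_3)$. Integrating out $\zeta$ replaces $f$ by $\log f$, which accounts uniformly for the appearance of Dubrovin duality in \cite{BMS}; see Example~\ref{ex:ade}.

\subsection{Organisation of the paper}
Section~\ref{sec:geom} collects the geometry of general arrangement varieties, and Section~\ref{sec:modules} defines the two $D$-modules. The theorems are stated at the start of Section~\ref{sec:main}. We treat the classical limit in Section~\ref{sec:classical} and find generators of $\cG$ in Section~\ref{sec:gen}. The proofs are completed in Sections~\ref{sec:sol} and~\ref{sec:fano}, and Section~\ref{sec:ex} contains two examples. Cohomology has complex coefficients. The notation is summarised in Table~\ref{tab:not}.

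\begin{table}[t]
\begin{tabular}{|c|l|}\hline
$N$, $M$, $S$ & cocharacters and characters of $T$; $S=H_T^*(\mathrm{pt})=\mathrm{Sym}\,M_\bbC$\\ \hline
$c$, $r$, $\kappa$ & complexity, number of hyperplanes, $\kappa=r-c-1$\\ \hline
$\cD$, $\cD_i$ & boundary divisors of $X$; those over the $i$-th hyperplane\\ \hline
$\iota:X\to Z$, $\Sigma$ & the ambient toric orbifold and its fan\\ \hline
$\bbL$, $\NE$ & lattice of curve degrees; Mori cone of $Z$\\ \hline
$X_\sigma$, $\vartheta_\sigma$ & a closed stratum of $X$ and its mirror monomial\\ \hline
$\cY\supset\bbT$, $\omega$ & the mirror space, its dense torus and its volume form\\ \hline
\end{tabular}
\medskip
\caption{Notation.}\label{tab:not}
\end{table}

\section{Setup}

\subsection{Generalities on arrangement varieties}\label{sec:geom}

A smooth variety $X$ with an effective action of a torus $T$ is \emph{semi-projective} if it is projective over $\Spec\cO(X)$, and some cocharacter of $T$ grades $\cO(X)$ non-negatively with degree zero part $\bbC$. Projective varieties are included. By the Bia{\l}ynicki-Birula decomposition, $H_T^*(X)$ is then pure and free over $S$.

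\begin{defn}\label{def:arr}
A smooth semi-projective $T$-variety $X$ is a \emph{general arrangement variety} if it contains an invariant open set
\[
U\simeq T\times\big(\bbP^c\setminus(H_1\cup\dots\cup H_r)\big),\qquad c\ge1,\quad \kappa\coloneqq r-c-1\ge1,
\]
where the $H_i$ are hyperplanes in general position, and each component of $X\setminus U$ dominates either $\bbP^c$ or one of the $H_i$.
\end{defn}

Every smooth rational semi-projective variety of complexity one is of this kind, with $c=1$. Indeed, it contains an open set $T\times C$ with $C$ a curve, and $C\subset\bbP^1$ by L\"uroth's theorem. It suffices to shrink $C$.

Let $\cD$ be the set of components of $X\setminus U$. They are divisors, because $U$ is affine. The set $\cD_i$ of those lying over $H_i$ is the $i$-th \emph{leg}. It is non-empty, since $X$ has no non-constant invariant functions. The orders of vanishing of the units of $U$ along $D$ define a vector
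\[
v_D=(n_D,\;l_D\epsilon_{i(D)})\in\widetilde N\coloneqq N\oplus\bbZ^r/\bbZ(1,\dots,1).
\]
Here $l_D>0$ if $D\in\cD_{i(D)}$, and $l_D=0$ if $D$ lies in no leg. The open Bia{\l}ynicki-Birula cell is an affine bundle over a unirational projective manifold, so $X$ is simply connected and $\Pic X$ is torsion-free. As $\Pic U=0$, we obtain an exact sequence
\begin{equation}\label{eq:fanseq}
0\longrightarrow\bbL\longrightarrow\bbZ^\cD\stackrel{v}{\longrightarrow}\widetilde N\longrightarrow0,\qquad\bbL=\Hom(\Pic X,\bbZ),
\end{equation}
in which $d\in\bbL$ has coordinates $D\cdot d$.

For $\Psi\in\bbR^\cD$ put $|\Psi|=\sum_D\Psi_D$ and $a_i(\Psi)=\sum_{D\in\cD_i}l_D\Psi_D$. Let $a_{[1]}\le\dots\le a_{[r]}$ be the numbers $a_i$ in increasing order, and define
\[
\nu(\Psi)\coloneqq a_{[1]}+\dots+a_{[\kappa]}=\min_{|J|=\kappa}\ \sum_{j\in J}a_j(\Psi).
\]
This function is superadditive. The leg $j$ is \emph{low} for $\Psi$ if $a_j<a_{[\kappa+1]}$. Equivalently, $j$ belongs to every set $J$ attaining the minimum.

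\subsubsection{The ambient toric orbifold}
The equations of the $H_i$ embed $\bbC^{c+1}$ as a subspace $L\subset\bbC^r$ of codimension $\kappa$. Let $s_D$ be coordinates on $\bbC^\cD$ and set
\[
F_i=\prod_{D\in\cD_i}s_D^{l_D},\qquad\overline X=\{s\in\bbC^\cD:(F_1,\dots,F_r)\in L\}.
\]

\begin{prop}[\cite{HS,HHW}]\label{prop:cox}
The variety $\overline X$ is a normal complete intersection, and $\cO(\overline X)$ is the Cox ring of $X$.
\end{prop}

\begin{proof}
We recall the argument. The map $(F_1,\dots,F_r)$ is flat, so $\overline X$ is a complete intersection. By general position, the locus where two of the $s_D$ vanish has codimension two in $\overline X$, and $\overline X$ is smooth off this locus. Hence it is normal.

The canonical sections of the divisors $D$ map the universal torsor of $X$ to $\overline X$, isomorphically over $(\bbC^\times)^\cD$. The divisor $\{s_D=0\}$ is generically fibred over the image of $D$ in $\bbP^c$, and each fibre is an orbit of the preimage of $T$ in $(\bbC^\times)^\cD$. It is therefore dominated by the preimage of $D$. So the torsor and $\overline X$ have the same regular functions.
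\end{proof}

Let $K=\bbL\otimes\bbC^\times$. For every ample class $\theta$ we have $X=\overline X\git_\theta K$, and the semistable locus is the universal torsor. Fix a generic such $\theta$. We get a closed embedding
\[
\iota:X\longrightarrow Z\coloneqq[\bbC^\cD\git_\theta K]
\]
into a toric orbifold. Its fan $\Sigma$ is simplicial, with rays $v_D$ and support $\sum_D\bbR_{\ge0}v_D$. We regard cones as subsets $\sigma\subset\cD$, with indicator vectors $\one_\sigma$. We write $O_\sigma$ for the corresponding orbit and $Z_\sigma$ for its closure.

The letter $D$ also denotes the $T$-equivariant class of $\{s_D=0\}$, on $Z$ or on $X$. We identify $M_\bbC$ with $H^2_T(\mathrm{pt})$ with the sign for which
\begin{equation}\label{eq:linear}
\sum_D\langle\chi,n_D\rangle D=\chi\quad(\chi\in M),\qquad\qquad\sum_{D\in\cD_i}l_DD=F\quad(1\le i\le r).
\end{equation}
The second identity defines $F$, and $\iota_*1=F^\kappa$.

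A cone is a \emph{leaf cone} if it meets at most $c$ legs, and it is \emph{big} if it meets all of them. We call it \emph{relevant} in either case.

\begin{lem}\label{lem:cones}
The variety $X$ meets $O_\sigma$ if and only if $\sigma$ is relevant. In that case:
\begin{enumerate}
\item $\sigma$ is unimodular, and $X\cap O_\sigma\simeq T/T_\sigma\times U_\sigma$, where $T_\sigma$ is the stabiliser and $U_\sigma$ is a hyperplane arrangement complement, possibly a point;
\item the scheme $X_\sigma\coloneqq X\cap Z_\sigma$ is the reduced closure of $X\cap O_\sigma$;
\item if $\sigma$ is big, then $X_\sigma=Z_\sigma$, and there are $\kappa$ legs which each meet $\sigma$ in a single divisor, of multiplicity one. In particular $\nu(\one_\sigma)=\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
A non-zero vector of $L$ has at most $c$ vanishing coordinates. So $X\cap O_\sigma$ is empty unless $\sigma$ is relevant. If $\sigma$ is big, then $O_\sigma\subset X$ is a single $T$-orbit.

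Suppose that $\sigma$ is a leaf cone, missing the legs in $J$. The $F_j$ with $j\in J$ identify $O_\sigma/T$ with $(\bbC^\times)^J/\bbC^\times$. The scheme $X\cap O_\sigma$ is the preimage of a non-empty open subset of the linear space $\bigcap_{i\notin J}H_i$. Now $X_\sigma$ is cut out in $Z_\sigma$ by $\kappa$ equations, and all its other strata have codimension greater than $\kappa$. Hence $X_\sigma$ is irreducible, generically reduced and Cohen--Macaulay, so it is integral.

Unimodularity expresses that $K$ acts freely over $X$. For (3), the $\kappa$ equations of $\overline X$ have independent differentials at a point over $O_\sigma$. So at least $\kappa$ of the $\rd F_j$ are non-zero there.
\end{proof}

Let $\NE\subset\bbL_\bbR$ be the cone dual to the GIT chamber of $\theta$. It is strictly convex and contains the degrees of all curves in $X$.

\begin{lem}\label{lem:excess}
Let $\Psi,\Psi'\in\bbR^\cD$ satisfy $v(\Psi)=v(\Psi')$ and $\Psi\ge0$. If $\sigma=\{D:\Psi'_D>0\}$ is a cone, then $\Psi-\Psi'\in\NE$. If also $X\cap Z_\sigma\ne\emptyset$, then $\Psi-\Psi'$ is non-negative on all ample classes of $X$.
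\end{lem}

\begin{proof}
Let $\eta$ be a class for which some point over $Z_\sigma$ is semistable. Then $\eta=\sum_{D\notin\sigma}\eta_DD$ with $\eta_D\ge0$, and so $\eta\cdot(\Psi-\Psi')\ge0$.
\end{proof}

We write $H_{\rm loc}=H_T^*(X)\otimes_S\mathrm{Frac}\,S$.

\begin{lem}\label{lem:inj}
The map $\iota_*:H_T^*(X)\to H_T^*(Z)$ is injective, and the algebra $H_{\rm loc}$ is generated by the classes $D$.
\end{lem}

\begin{proof}
A component of $Z^T$ has the form $Z_\sigma$, where the span of $\sigma$ contains $N$. If $\sigma$ is big, it is a point. Otherwise let $J$ be the set of legs missed by $\sigma$. The fan of $Z_\sigma$ is complete, lives in $\bbZ^J/\bbZ(1,\dots,1)$, and has its rays among the $\epsilon_j$. So the coarse space of $Z_\sigma$ is a projective space with coordinates $(F_j)_{j\in J}$, and $X$ meets it in a linear subspace.

On fixed loci, therefore, push-forward is injective and restriction is surjective. The lemma follows by localisation, since $H_T^*(X)$ is torsion-free and $H_T^*(Z)$ is generated by the $D$.
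\end{proof}

\subsection{The two $D$-modules}\label{sec:modules}

\subsubsection{Equivariant quantum cohomology}
Let $\star_\tau$ be the big equivariant quantum product of $X$, with Novikov variables $Q^d$, $d\in\bbL$. It is defined over $S$, because the evaluation maps are proper. Write $\partial_DQ^d=(D\cdot d)Q^d$. The quantum connection is given by the operators
\[
z\partial_D+D\star_\tau,\qquad z\partial_\alpha+\alpha\star_\tau\quad(\alpha\in H_T^*(X)).
\]
The two-point descendant invariants form an operator $\mathsf J(\tau)=\mathrm{id}+O(z^{-1})$ satisfying \cite{Giv04}
\begin{equation}\label{eq:fund}
(z\partial_D+D)\mathsf J=\mathsf J\circ(D\star_\tau),\qquad z\partial_\alpha\mathsf J=\mathsf J\circ(\alpha\star_\tau),\qquad\mathsf J(\tau)1=1+\tau/z+O(z^{-2}).
\end{equation}

For a divisor class $p$ and $k\in\bbZ$, define Laurent series in $z^{-1}$ by
\begin{equation}\label{eq:poch}
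(p)_0=[p]_0=1,\qquad(p)_{k+1}=(p-kz)\,(p)_k,\qquad[p]_{k+1}=(p+kz)\,[p]_k .
\end{equation}
Both are divisible by $p$ when $k>0$.

\begin{thm}[\cite{Webb,Zhou}]\label{thm:I}
Let $I\in H_T^*(X)((z^{-1}))[\![Q]\!]$ be the equivariant small quasimap $I$-function of $\overline X\git_\theta K$. Then
\[
\iota_*I=\sum_{d\in\bbL}Q^d\,\big([F]_{1+F\cdot d}\big)^\kappa\prod_D(D)_{-D\cdot d},
\]
and $I\in\mathsf J(\tau_0)H_{\rm loc}[z][\![Q]\!]$ for some $\tau_0\in H_{\rm loc}[\![Q]\!]$ vanishing at $Q=0$.
\end{thm}

The formula is the equivariant quantum Lefschetz theorem without convexity of \cite[\S1.1]{Webb}. There, with $\sigma=\{D:D\cdot d<0\}$, the fixed locus of degree $d$ has virtual class $\prod_{D\in\sigma}D$ on $X$ if $F\cdot d\ge0$, and $[Z_\sigma]$ otherwise.

By \cite[\S1.12]{Zhou}, the $I$-function lies on Givental's cone for any GIT quotient of an affine local complete intersection whose stable and semistable loci agree and are smooth. The second assertion then follows from the description of that cone in \cite{Giv04}. The constructions of \cite{Zhou} are equivariant for $T$. One can also deduce the equivariant statement by applying that theorem to finite-dimensional approximations of the Borel construction and keeping only fibre classes.

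\subsubsection{The Landau--Ginzburg mirror}
Let
\[
\cY=T^\vee\times\{x_1\cdots x_r=w_1\cdots w_\kappa\}\subset T^\vee\times\bbC^r\times\bbC^\kappa,
\]
and let $\bbT$ be its dense torus. The form $\omega=w_1\cdots w_\kappa\,\omega_\bbT$, with $\omega_\bbT$ an invariant volume form on $\bbT$, generates the canonical sheaf of $\cY$. A monomial $\zeta^nx^aw^b$ is \emph{regular} on $\cY$ if and only if $a_i+b_k\ge0$ for all $i$ and $k$.

By splitting \eqref{eq:fanseq}, choose monomials $q_D$ in the Novikov variables with $\prod_Dq_D^{D\cdot d}=Q^d$. Put
\begin{equation}\label{eq:xi}
\xi_D=q_D\,\zeta^{n_D}x_{i(D)}^{l_D},\qquad\text{so that}\qquad\xi^d=Q^d(w_1\cdots w_\kappa)^{F\cdot d}\quad(d\in\bbL).
\end{equation}
To a relevant cone we attach the regular monomial
\[
\vartheta_\sigma=\prod_{D\in\sigma}\xi_D\quad(\sigma\text{ a leaf cone}),\qquad\quad
\vartheta_\sigma=\frac1{x_1\cdots x_r}\prod_{D\in\sigma}\xi_D\quad(\sigma\text{ big}).
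\]
By Lemma~\ref{lem:pres} below and the graded Nakayama lemma, we may choose a set $\sB$ of relevant cones for which the $[X_\sigma]$ form an $S$-basis of $H_T^*(X)$. The superpotential is
\[
W=W^+-\sum_{k=1}^\kappa w_k,\qquad W^+=\sum_D\xi_D+\sum_{\sigma\in\sB}y_\sigma\vartheta_\sigma .
\]
Note that $W^+$ is a polynomial in $\zeta^{\pm1}$ and $x$.

As in the toric case \cite{Iri17,CCIT}, a completion is needed. Fix $m\ge1$ such that every lattice point of every cone of $\Sigma$ has coordinates in $\frac1m\bbZ$ with respect to the rays of that cone. Let
\[
\Lambda=S[z][\![\NE\cap\tfrac1m\bbL]\!][\![y]\!],
\]
and let $\fm$ be the ideal generated by the $y_\sigma$ and the $Q^d$ with $d\ne0$.

Every monomial can be written as $Q^d\xi^\Psi w^b$ with $d\in\frac1m\bbL$, $\Psi\in\bbZ^\cD$ and $b\in\bbZ^\kappa$. By \eqref{eq:xi}, the vector $d+\Psi$ is independent of this expression. The monomial is \emph{effective} if $d+\Psi\in\bbR^\cD_{\ge0}+\NE$. By Lemma~\ref{lem:excess} there is then a unique decomposition
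\[
d+\Psi=\Psi^\circ+d^\circ,\qquad\Psi^\circ\ge0,\quad\supp\Psi^\circ\in\Sigma,\quad d^\circ\in\NE\cap\tfrac1m\bbL .
\]
We call $\supp\Psi^\circ$ the \emph{cone} of the monomial and $d^\circ$ its \emph{excess}. Let $R$ be the $\fm$-adic completion of the $S[z,y]$-algebra spanned by the effective monomials. Those of excess zero form a topological $\Lambda$-basis of $R$.

Let $\cH$ be the quotient of $R\,\omega$ by the image of $z\rd+\rd(W-\lambda\cdot\log\zeta)\wedge$ on logarithmic forms with coefficients in $R$, where $\lambda$ stands for the equivariant parameters. Explicitly, for $f=Q^d\zeta^nx^aw^b$ the relations are
\begin{align}
\big(z\langle\chi,n\rangle+\partial_\chi W^+-\chi\big)f\omega&=0&&(\chi\in M),\label{eq:R1}\\
\big(z(a_i+b_k+1)+x_i\partial_{x_i}W^+-w_k\big)f\omega&=0&&(1\le i\le r,\ 1\le k\le\kappa),\label{eq:R2}
\end{align}
where $\partial_\chi\zeta^n=\langle\chi,n\rangle\zeta^n$.

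Extend $\partial_D$ to $R$ by letting it multiply $Q^d\xi^\Psi w^b$ by $D\cdot d+\Psi_D$. In the corresponding gauge, the Gauss--Manin connection on $\cH$ reads
\[
z\nabla_D(f\omega)=(z\partial_Df+f\,\partial_DW)\,\omega,\qquad z\nabla_\sigma(f\omega)=(z\partial_{y_\sigma}f+f\vartheta_\sigma)\,\omega .
\]

\begin{defn}
The \emph{Gauss--Manin system} $\cG\subset\cH$ consists of the classes $f\omega$, where $f\in R$ involves only regular monomials. It is preserved by $z\nabla$.

The \emph{algebraic} Gauss--Manin system $\cG^{\rm alg}$ is defined in the same way at $y=0$, with $R$ replaced by $S[z][\bbL]\otimes\cO(\bbT)$.
\end{defn}

These constructions are homogeneous when $\xi_D$, $w_k$, $z$ and $\chi$ have degree one and $\deg y_\sigma=1-\deg\vartheta_\sigma$. By adjunction, $\deg Q^d=c_1(X)\cdot d$.

\section{Mirror symmetry}\label{sec:main}

Throughout this section, $X$ is a general arrangement variety.

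\begin{thm}[Mirror symmetry for big quantum cohomology]\label{thm:main}
The module $\cG$ is free over $\Lambda$, with basis $\{\vartheta_\sigma\omega\}_{\sigma\in\sB}$. There are a mirror map
\[
\tau(Q,y)\in H_T^*(X)[\![Q,y]\!],\qquad\tau\equiv\sum_{\sigma\in\sB}y_\sigma[X_\sigma]\mod(Q)+(y)^2,
\]
and an isomorphism of $\Lambda$-modules
\[
\Mir:\cG\longrightarrow H_T^*(X)\otimes_S\Lambda,\qquad\Mir(\vartheta_\sigma\omega)\equiv[X_\sigma]\mod\fm,
\]
which takes the Gauss--Manin connection to the pull-back of the quantum connection under $\tau$. Moreover $\iota_*\circ\mathsf J(\tau)\circ\Mir$ is the explicit series $\Theta$ of \eqref{eq:Theta}.
\end{thm}

To state the second theorem, regard the $\xi_D$ as independent variables and introduce a further variable $u$. Put $\bar e_\Psi=\xi^\Psi u^{-\nu(\Psi)}$. Since $\nu$ is superadditive,
\[
B=\bigoplus_{\Psi\in\bbN^\cD}S[u]\,\bar e_\Psi\qquad\text{and}\qquad B_\bbL=\bigoplus_{\Psi\in\bbZ^\cD}S[u]\,\bar e_\Psi
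\]
are rings. The second is an $S[\bbL]$-algebra through $Q^d=\bar e_d$. In both we consider the relations
\begin{gather}
\sum_D\langle\chi,n_D\rangle\xi_D=\chi,\qquad\qquad\sum_{D\in\cD_i}l_D\xi_D=u,\label{eq:b}\\
\bar e_\Psi=\sum_{D\in\cD_j}l_D\,\frac{\xi_D\,\bar e_\Psi}u\qquad\text{if $j$ is low for $\Psi$.}\label{eq:c}
\end{gather}
Each term of \eqref{eq:c} lies in the ring, because increasing a low $a_j$ increases $\nu$.

\begin{thm}[Mirror symmetry for Fano varieties]\label{thm:fano}
Let $X$ be Fano. There is a polynomial $h(Q)$ of degree one with the following properties.
\begin{enumerate}
\item There is an isomorphism $\cG^{\rm alg}\simeq H_T^*(X)[z][\bbL]$ which sends $\omega$ to $1$, and the Gauss--Manin connection of $W-h$ to the small quantum connection.
\item The small equivariant quantum cohomology ring of $X$, with the Novikov variables inverted, is the quotient of $B_\bbL$ by \eqref{eq:b} and \eqref{eq:c}. The class $D$ corresponds to $\xi_D-\partial_Dh$.
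\item If $\kappa=1$, then $\cG^{\rm alg}$ is the usual Brieskorn lattice of
\[
\sum_D\xi_D-x_1\cdots x_r-\lambda\cdot\log\zeta\qquad\text{on }\ T^\vee\times\bbC^r,
\]
and the ring in \textup{(2)} is the Jacobian ring of this function. These two identifications remain valid at $\lambda=0$.
\end{enumerate}
\end{thm}

\subsection{The classical limit}\label{sec:classical}

We begin with a variant of the presentations of Brion \cite{Brion} and Totaro \cite{Tot}. We view $\mu\in\widetilde N^\vee$ as a rational function on $Z$, of weight $\mu|_N$ for $T$.

\begin{lem}\label{lem:pres}
The $S$-module $H_T^*(X)$ is generated by the classes $[X_\sigma]$ of the relevant cones. The relations are generated by
\begin{equation}\label{eq:pres}
\mu|_N\cdot[X_\sigma]=\sum_{D\notin\sigma}\langle\mu,v_D\rangle\,[D\cap X_\sigma],\qquad\mu\in\sigma^\perp,
\end{equation}
where $[D\cap X_\sigma]$ is the cycle of the scheme-theoretic intersection.
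\end{lem}

\begin{proof}
Let $Y$ be a closed union of strata. Let $P(Y)=\bigoplus_kW_{-2k}H^{{\rm BM},T}_{2k}(Y)$ be the lowest weight part of its even equivariant Borel--Moore homology. Let $P'(Y)$ be the module with the generators and relations attached to the strata of $Y$. We show by induction that $P'(Y)\to P(Y)$ is bijective.

Let $X\cap O_\sigma$ be open in $Y$, with complement $Y'$. Its equivariant cohomology is $S_\sigma\otimes H^*(U_\sigma)$, where $S_\sigma=S/(\mu|_N:\mu\in\sigma^\perp)$. The group $H^j(U_\sigma)$ is pure of weight $2j$. The long exact sequence of the pair therefore gives an exact sequence
\[
S_\sigma\otimes H^1(U_\sigma)\longrightarrow P(Y')\longrightarrow P(Y)\longrightarrow S_\sigma\longrightarrow0 .
\]
The group $H^1(U_\sigma)$ is spanned by the forms $\rd\log\mu$ with $\mu\in\sigma^\perp$ and $\mu|_N=0$. These map to the divisors of the functions $\mu$, which vanish in $P'(Y)$. The cokernel of $P'(Y')\to P'(Y)$ is also $S_\sigma$, and the induction step follows.

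Finally, $H_T^*(X)$ is pure, and the stratification shows that all its weights are even. Hence it equals $P(X)$.
\end{proof}

Let $A$ be the quotient of $B$ by \eqref{eq:b}, \eqref{eq:c} and
\begin{equation}\label{eq:a}
\bar e_\Psi=0\qquad\text{if }\supp\Psi\notin\Sigma .
\end{equation}
Multiples of \eqref{eq:c} give nothing new. Indeed, write $\bar e_\Psi\bar e_{\Psi'}=u^t\bar e_{\Psi+\Psi'}$ and multiply \eqref{eq:c} by $\bar e_{\Psi'}$. If $t>0$, the result is a multiple of \eqref{eq:b}, as is $u$ times \eqref{eq:c}. If $t=0$, every set $J$ computing $\nu(\Psi+\Psi')$ also computes $\nu(\Psi)$. So $j$ is low for $\Psi+\Psi'$, and the result is another instance of \eqref{eq:c}.

We abbreviate $\bar e_{\one_\sigma}$ to $\bar e_\sigma$, and $\Psi+\one_{\{D\}}$ to $\Psi+D$.

\begin{prop}\label{prop:classical}
The rule $[X_\sigma]\mapsto\bar e_\sigma$ defines a surjection of $S$-modules $H_T^*(X)\to A$.
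\end{prop}

\begin{proof}
\emph{The map is well defined.} By \eqref{eq:b}, for all $\mu\in\widetilde N^\vee$ we have
\begin{equation}\label{eq:mu}
\sum_D\langle\mu,v_D\rangle\xi_D=\mu|_N\qquad\text{in }A .
\end{equation}
By Lemma~\ref{lem:pres}, it suffices to show that the cycle $[D\cap X_\sigma]$ is sent to $\xi_D\bar e_\sigma$ for $D\notin\sigma$. Put $\sigma'=\sigma\cup\{D\}$. If $\sigma'$ is not a cone, both vanish. If $\sigma$ and $\sigma'$ are both leaf cones or both big, then $D\cap X_\sigma=X_{\sigma'}$ and $\xi_D\bar e_\sigma=\bar e_{\sigma'}$, by Lemma~\ref{lem:cones}.

In the remaining case $\sigma'$ meets exactly $c+1$ legs. Let it miss the legs $1,\dots,\kappa$. Then $D\cap X_\sigma$ is the subscheme $F_1=\dots=F_\kappa=0$ of $Z_{\sigma'}$. Its cycle is
\[
\sum_{D_j\in\cD_j}l_{D_1}\cdots l_{D_\kappa}\,[Z_\rho],\qquad\rho=\sigma'\cup\{D_1,\dots,D_\kappa\}\in\Sigma .
\]
On the other hand $\xi_D\bar e_\sigma=\bar e_{\sigma'}$. Applying \eqref{eq:c} to the missing legs in turn gives
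\[
\bar e_{\sigma'}=\sum_{D_j\in\cD_j}l_{D_1}\cdots l_{D_\kappa}\,\xi^{\one_\rho}u^{-\kappa}.
\]
The terms with $\rho\notin\Sigma$ vanish. In the others $\xi^{\one_\rho}u^{-\kappa}=\bar e_\rho$, by Lemma~\ref{lem:cones}(3). So the two expressions agree.

\emph{The map is surjective.} For $\sigma\in\Sigma$, let $A_\sigma$ be the span of the $u^t\bar e_\Psi$ with $\supp\Psi\supseteq\sigma$, modulo those with $\supp\Psi\supsetneq\sigma$. It suffices to show that $A_\sigma=S\bar e_\sigma$ if $\sigma$ is relevant, and that $A_\sigma=0$ otherwise. Let $\supp\Psi=\sigma$.

If $\sigma$ is not relevant, any leg that it misses is low for $\Psi$. Then $\bar e_\Psi=0$ in $A_\sigma$, by \eqref{eq:c}.

Let $\sigma$ be relevant. The $\xi_D$ with $D\notin\sigma$ act by zero on $A_\sigma$, and the $v_D$ with $D\in\sigma$ are independent. So by \eqref{eq:mu} and \eqref{eq:b}, all the $\xi_D$ and $u$ act as elements of $S$. If $\sigma$ is a leaf cone, then $\bar e_\Psi=\xi^{\Psi-\one_\sigma}\bar e_\sigma$, and we are done.

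If $\sigma$ is big, let $D_j\in\cD_j$, $1\le j\le\kappa$, be the divisors provided by Lemma~\ref{lem:cones}(3). In $A_\sigma$ we have
\[
\bar e_{\Psi+D_j}=\begin{cases}\xi_{D_j}\bar e_\Psi/u=\bar e_\Psi&\text{if $j$ is low for $\Psi$, by \eqref{eq:c}},\\ \xi_{D_j}\bar e_\Psi&\text{otherwise.}\end{cases}
\]
We may therefore assume that $\Psi_{D_j}=1$ for all $j\le\kappa$. Then $\nu(\Psi)=\kappa$, and again $\bar e_\Psi=\xi^{\Psi-\one_\sigma}\bar e_\sigma$.
\end{proof}

\subsection{Generators of the Gauss--Manin system}\label{sec:gen}

We lift $\bar e_\Psi$ to the function
\[
e_\Psi=\xi^\Psi\prod_{k=1}^\kappa w_k^{-a_{[k]}(\Psi)}
\]
on $\bbT$. Then $e_{\one_\sigma}=\vartheta_\sigma$ for relevant $\sigma$, and $e_{\Psi+d}=Q^de_\Psi$ for $d\in\bbL$.

A monomial is \emph{admissible} if it has the form $Q^dw^be_\Psi$ with $b\ge0$. Equivalently, $\zeta^nx^aw^b$ is admissible when $a_{[k]}+b_k\ge0$ for all $k$. Since $a_{[k]}$ is monotone in $a$, regular monomials are admissible, and so is the product of a regular and an admissible monomial.

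\begin{lem}\label{lem:div}
Let $j$ be low for $\Psi$, and let $k\le\kappa$ be the largest index with $a_{[k]}(\Psi)=a_j(\Psi)$. Then the relation \eqref{eq:R2} for $f=Q^de_\Psi/w_k$ reads
\begin{equation}\label{eq:div}
Q^de_\Psi\,\omega=\partial_{x_j}W^+\cdot Q^d\,\frac{x_je_\Psi}{w_k}\,\omega ,
\end{equation}
and all its terms are admissible.
\end{lem}

\begin{proof}
For this $f$ we have $a_j+b_k+1=0$, which gives \eqref{eq:div}. Since $a_j+1\le a_{[k+1]}$, multiplication by $x_j$ increases $a_{[k]}$ by one. Hence $x_je_\Psi/w_k$ is admissible, and $\partial_{x_j}W^+$ is regular.
\end{proof}

By the \emph{admissible relations} we mean \eqref{eq:div}, together with \eqref{eq:R1} and \eqref{eq:R2} for admissible $f$.

\begin{prop}\label{prop:gen}
If $f\in R$ involves only admissible monomials, then the class of $f\omega$ in $\cH$ is a $\Lambda$-linear combination of the $\vartheta_\sigma\omega$, $\sigma\in\sB$. In particular, these classes generate $\cG$.
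\end{prop}

\begin{proof}
Let $\cF$ be the $S[z,y]$-span of the effective admissible monomials. Let $\cA$ be the quotient of $\cF/\fm\cF$ by the admissible relations among effective monomials. It suffices to show that the $\vartheta_\sigma$, $\sigma\in\sB$, generate $\cA$ over $S[z]$. The proposition then follows by successive approximation, in which the coefficients and the primitives of the relations converge $\fm$-adically.

The module $\cA$ is spanned by monomials $Q^dw^be_\Psi$ of excess zero. Multiplication by $\xi_D$ either kills such a monomial modulo $\fm$ or adds $D$ to its cone.

Suppose that the cone of the monomial is not relevant, and let $j$ be a leg that it misses. Then $j$ is low for $d+\Psi$, hence for $\Psi$. If $b=0$, the relation \eqref{eq:div} expresses the monomial through monomials with larger cones. If $b_k>0$, the relation \eqref{eq:R2} for $Q^dw^be_\Psi/w_k$ does the same, up to a term with smaller $b$. By induction, $\cA$ is spanned by monomials with relevant cones.

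Relevant cones are unimodular. So these monomials can be written as $w^be_\Psi$ with $\Psi\in\bbN^\cD$ supported on a relevant cone. Their degrees $|b|+|\Psi|-\nu(\Psi)$ are non-negative, by Lemma~\ref{lem:cones}(3). By the graded Nakayama lemma, we may now work modulo $z$.

In $\cA/z\cA$, the relations \eqref{eq:R2} give $w_kf=w_1f$ for all admissible $f$. Therefore the $S$-linear map
\[
B\longrightarrow\cA/z\cA,\qquad u^t\bar e_\Psi\longmapsto w_1^te_\Psi,
\]
is surjective. It kills the multiples of \eqref{eq:b}, by \eqref{eq:R1} and \eqref{eq:R2}. It kills \eqref{eq:c}, by \eqref{eq:div}. It kills the multiples of \eqref{eq:a}, because the corresponding monomials have non-zero excess. So it factors through $A$, and we conclude by Proposition~\ref{prop:classical}.
\end{proof}

\subsection{Hypergeometric solutions}\label{sec:sol}

Define series with coefficients in $H_T^*(Z)((z^{-1}))$ by
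\begin{equation}\label{eq:Theta}
\begin{aligned}
\Theta_0\big(Q^{d'}\xi^\Psi w^b\,\omega\big)&=\sum_{d\in\bbL}Q^{d+d'}\prod_D(D)_{\Psi_D-D\cdot d}\ \prod_{k=1}^\kappa[F]_{1+b_k+F\cdot d},\\
\Theta(f\omega)&=\Theta_0\big(f\,e^{\sum_\sigma y_\sigma\vartheta_\sigma/z}\,\omega\big).
\end{aligned}
\end{equation}
This is compatible with \eqref{eq:xi}. The term indexed by $d$ vanishes unless
\[
\sigma(d)\coloneqq\{D:\Psi_D>D\cdot d\}
\]
is a cone. For an effective monomial, Lemma~\ref{lem:excess} then gives $d+d'\in d^\circ+\NE$. Hence $\Theta$ is a continuous $\Lambda$-linear map on $R\,\omega$.

\begin{lem}\label{lem:Theta}
The map $\Theta$ descends to $\cH$, and
\[
\Theta\circ z\nabla_D=(z\partial_D+D)\circ\Theta,\qquad\Theta\circ z\nabla_\sigma=z\partial_{y_\sigma}\circ\Theta .
\]
On $\cG$ its coefficients lie in $\iota_*H_T^*(X)$. For relevant $\sigma$ we have $\Theta(\vartheta_\sigma\omega)\equiv\iota_*[X_\sigma]$ modulo $\fm$.
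\end{lem}

\begin{proof}
Conjugation by the exponential in \eqref{eq:Theta} reduces the first assertions to $\Theta_0$ and $y=0$. By \eqref{eq:poch}, multiplying the argument by $\xi_D$ or by $w_k$ multiplies the term indexed by $d$ by
\[
D-(\Psi_D-D\cdot d)z\qquad\text{or}\qquad F+(1+b_k+F\cdot d)z,
\]
respectively. Substitute these factors into \eqref{eq:R1} and \eqref{eq:R2}. The results vanish by \eqref{eq:linear} and $v(d)=0$. The formula for $\nabla_D$ follows in the same way.

Let the monomial be regular. If $b_k+F\cdot d\ge0$ for all $k$, the term indexed by $d$ is divisible by $F^\kappa=\iota_*1$. Otherwise $a_i(\Psi-d)>0$ for all $i$, so $\sigma(d)$ meets every leg. The term is then zero or a multiple of the class of $Z_{\sigma(d)}\subset X$. In both cases it lies in the ideal $\iota_*H_T^*(X)$.

Finally, modulo $\fm$ the series $\Theta(\vartheta_\sigma\omega)$ is $F^\kappa\prod_{D\in\sigma}D$ for a leaf cone, and $\prod_{D\in\sigma}D$ for a big cone. This is $\iota_*[X_\sigma]$.
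\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:inj} and~\ref{lem:Theta}, the map $\Phi=\iota_*^{-1}\Theta$ is defined on $\cG$, and $\Phi(\vartheta_\sigma\omega)\equiv[X_\sigma]$ modulo $\fm$. The generators in Proposition~\ref{prop:gen} are therefore independent, so they form a basis.

In this basis, $\Phi$ is a matrix over $S((z^{-1}))[\![Q,y]\!]$ congruent to the identity. It has a unique Birkhoff factorisation
\[
\Phi=\Phi_-\circ\Mir,
\]
where $\Phi_-=\mathrm{id}+O(z^{-1})$, and $\Mir$ is invertible over $\Lambda$ and congruent to the identity. Define $\tau$ by $\Phi_-1=1+\tau/z+O(z^{-2})$.

The map $\Mir$ takes $z\nabla_D$ and $z\nabla_\sigma$ to operators $z\partial_D+C_D$ and $z\partial_{y_\sigma}+C_\sigma$, where the $C$'s are matrices over $\Lambda$. By Lemma~\ref{lem:Theta},
\[
(z\partial_D+D)\Phi_-=\Phi_-C_D,\qquad z\partial_{y_\sigma}\Phi_-=\Phi_-C_\sigma .
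\]
Expanding at $z=\infty$ shows that the $C$'s do not depend on $z$, and that $C_D\equiv D\cup{}$ modulo $\fm$. Together with flatness, it also gives
\begin{equation}\label{eq:flat}
[C_D,C_\sigma]=0,\qquad\partial_{y_\sigma}C_D=\partial_DC_\sigma,\qquad C_\sigma1=\partial_{y_\sigma}\tau .
\end{equation}
As $z\nabla_\sigma\omega=\vartheta_\sigma\omega$, we have $C_\sigma1\equiv[X_\sigma]$ modulo $\fm$. This is the stated expansion of $\tau$. It remains to prove that the $C$'s coincide with
\[
C'_D=(D+\partial_D\tau)\star_\tau,\qquad C'_\sigma=(\partial_{y_\sigma}\tau)\star_\tau .
\]
For this purpose we may extend scalars from $S$ to its fraction field.

Suppose first that $y=0$. Then $\Phi(\omega)=I$, by Theorem~\ref{thm:I}. By Lemma~\ref{lem:inj}, there are monomials $P_\alpha$ in the classes $D$ which form a basis of $H_{\rm loc}$. Consider the two modules
\[
\Phi_-H_{\rm loc}[z][\![Q]\!]\qquad\text{and}\qquad\mathsf J(\tau_0)H_{\rm loc}[z][\![Q]\!].
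\]
Both contain $I$ and are stable under the operators $z\partial_D+D$. The vectors $P_\alpha(z\partial_D+D)I$ reduce to the $P_\alpha$ at $Q=0$, so they form a basis of each. Thus the two modules are equal. By uniqueness of the Birkhoff factorisation, $\Phi_-=\mathsf J(\tau_0)$. Hence $\tau=\tau_0$ and $C_D=C_D'$ at $y=0$, by \eqref{eq:fund}.

We extend this to all $y$ by the reconstruction argument of \cite{HM,Iri08}. The matrices $C'$ also satisfy \eqref{eq:flat}. Assume that $C_D\equiv C_D'$ modulo $(y)^n$. The vector $1$ is cyclic for the $C_D$. So the first and third identities in \eqref{eq:flat} give $C_\sigma\equiv C'_\sigma$ modulo $(y)^n$. The second then gives $C_D\equiv C'_D$ modulo $(y)^{n+1}$. By induction, $C=C'$.

Finally, $\Phi_-$ and $\mathsf J(\tau)$ satisfy the same equations in $y$ and agree at $y=0$. So they are equal.
\end{proof}

\subsection{The Fano case}\label{sec:fano}

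Let $X$ be Fano, with Mori cone $\NE(X)$. We remove the completion by means of the following estimate. For $c=1$, the inequality \eqref{eq:platonic} in its proof is the Platonic condition of \cite{ABHW}.

\begin{lem}\label{lem:platonic}
There is an $\varepsilon>0$ such that $\deg e_\Psi\ge\varepsilon|\Psi|$ for all $\Psi\in\bbN^\cD$.
\end{lem}

\begin{proof}
Let $L_i=\max_{D\in\cD_i}l_D$. Choose $\Psi\in\bbN^\cD$ supported on one divisor of multiplicity $L_i$ in each leg, with all $a_i(\Psi)$ equal to some $a>0$. This defines a non-negative grading of $\cO(\overline X)$, in which the generator of the canonical module has weight $|\Psi|-\kappa a$.

That weight is a positive multiple of the log discrepancy of the divisorial valuation defined by the grading. The Cox ring of a Fano manifold is log terminal \cite{GOST}. So the weight is positive, that is,
\begin{equation}\label{eq:platonic}
\sum_{i=1}^r\frac1{L_i}>\kappa .
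\end{equation}
Choose $0<\beta_i<1/L_i$ with $\sum_i\beta_i=\kappa$. For every $\Psi\ge0$ we have
\[
\nu(\Psi)\le\sum_i\beta_ia_i(\Psi)\le\max_i(\beta_iL_i)\,|\Psi| .
\]
Since $\deg e_\Psi=|\Psi|-\nu(\Psi)$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fano}]
Set $y=0$. Let $\cA^+$ be the $S[z][\NE(X)\cap\bbL]$-span of the $w^be_\Psi$ with $b,\Psi\ge0$, modulo the admissible relations among them. Define $A^+$ likewise from the $u^t\bar e_\Psi\in B_\bbL$, without $z$, using \eqref{eq:b} and \eqref{eq:c}. By Lemma~\ref{lem:platonic}, these are non-negatively graded modules over positively graded rings. As in Proposition~\ref{prop:gen}, $A^+$ surjects onto $\cA^+/z\cA^+$.

We claim that \eqref{eq:a} holds in $A^+/(Q)$. Let $\supp\Psi\notin\Sigma$, and apply \eqref{eq:c} to $\bar e_\Psi$ repeatedly. Each step preserves the degree and increases $|\Psi|$. So the process stops, by Lemma~\ref{lem:platonic}. It ends with terms $u^t\bar e_{\Psi'}$, where $\Psi'\ge\Psi$ has no low leg.

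Write $\Psi'=\Psi^\circ+d^\circ$. Then $d^\circ\ne0$, and $\Psi^\circ$ has no low leg either. Hence the cone $\supp\Psi^\circ$ is relevant. By Lemmas~\ref{lem:cones} and~\ref{lem:excess}, $\Psi^\circ$ is integral and $d^\circ\in\NE(X)$. So $\bar e_{\Psi'}=Q^{d^\circ}\bar e_{\Psi^\circ}$, which proves the claim.

By Proposition~\ref{prop:classical} and the graded Nakayama lemma, $A^+$ and $\cA^+$ are generated by the elements indexed by $\sB$. Since $X$ is projective, $\bbN^\cD+\bbL=\bbZ^\cD$. So $\cA^+[Q^{-1}]$ contains every admissible monomial, and it surjects onto $\cG^{\rm alg}$. The map $\Theta_0$ is defined on $\cG^{\rm alg}$ after inverting $Q$, and it shows that the $\vartheta_\sigma\omega$ are independent there. We obtain isomorphisms of free modules
\begin{equation}\label{eq:alg}
\cA^+[Q^{-1}]\simeq\cG^{\rm alg},\qquad A^+[Q^{-1}]\simeq\cG^{\rm alg}/z\cG^{\rm alg}.
\end{equation}

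(1) By the proof of Lemma~\ref{lem:Theta}, a non-zero term of $\Theta_0(\vartheta_\sigma\omega)$ has $X\cap Z_{\sigma(d)}\ne\emptyset$. Hence $d\in\NE(X)$, by Lemma~\ref{lem:excess}. So the matrices $\Mir^{\pm1}$ involve only variables of positive degree. Being homogeneous, they are polynomial, and $\Mir$ restricts to the required isomorphism.

Homogeneity also gives $I=1+h(Q)/z+O(z^{-2})$, with $h$ a scalar polynomial of degree one. Therefore $\Mir(\omega)=1$ and $\tau=h\cdot1$. The pull-back of the quantum connection is $z\partial_D+D\star+\partial_Dh$. Subtracting $h$ from $W$ removes the last term.

(2) The ring in the statement is $A^+[Q^{-1}]$. Under \eqref{eq:alg} and (1), its unit goes to $1$, and multiplication by $\xi_D-\partial_Dh$ becomes $D\star$. The classes $D$ generate quantum cohomology over the fraction field of $S[\bbL]$, by Lemma~\ref{lem:inj}. So this isomorphism of free modules is multiplicative.

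(3) If $\kappa=1$, admissible monomials are regular. The admissible relations are then twisted differentials of regular forms on $T^\vee\times\bbC^r$. For \eqref{eq:div}, the primitive is the contraction of $(x_je_\Psi/w_1)\,\omega$ with $\partial_{x_j}$. Hence the first isomorphism in \eqref{eq:alg} factors as two surjections through the Brieskorn lattice, and both are bijective. Setting $z=0$ gives the Jacobian ring. Setting $\lambda=0$ commutes with taking cokernels.
\end{proof}

\subsection{Examples}\label{sec:ex}

\begin{example}[The quadric threefold]
Let $X=\{s_1s_2+s_3s_4+s_5^2=0\}\subset\bbP^4$, with its two-dimensional torus. Here $c=1$, $r=3$, $h=0$ and
\[
W=x_1(1+\zeta_1)+x_2(1+\zeta_2)+\frac{Qx_3^2}{\zeta_1\zeta_2}-x_1x_2x_3 .
\]
At $\lambda=0$ there are three critical points with $\zeta=(1,1)$, $x=(p,p,2/p)$ and $p^3=4Q$. There is a fourth with $\zeta=(-1,-1)$ and $x=0$. They match the relation $p^4=4Qp$ of quantum cohomology. The fourth point lies outside the torus $\bbT$, and it is the one missed by Givental's mirror; see \cite{PRW} for a different remedy.
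\end{example}

\begin{example}[ADE resolutions and Dubrovin duality]\label{ex:ade}
Suppose that $c_1(X)=0$. Then the grading comes from a cocharacter of $\bbT$, under which $W|_{y=0}$ has weight one.

Let $X$ be a du~Val resolution, with the $\bbC^\times$-action which fixes pointwise the marked exceptional curve $D_0$ of \cite{BMS}. Then $c=1$ and $r=3$, and $D_0$ dominates $\bbP^1$. The $i$-th leg is a chain of curves of multiplicities $1,\dots,L_i$, the last of which is not compact. The triple $(L_1,L_2,L_3)$ is
\[
(k,\,l+1-k,\,1)\ \text{ for }\mathrm A_l,\qquad(2,2,l-2)\ \text{ for }\mathrm D_l,\qquad(2,3,l-3)\ \text{ for }\mathrm E_l,
\]
where $k$ is the marked node. We have $n_{D_0}=1$, so $\zeta$ has degree one. Rescale each $x_i$ by a power of $\zeta$ so that it has degree zero. At $y=0$ we then have
\[
W=\zeta f,\qquad f=q_0+\sum_{i=1}^3\sum_{j=1}^{L_i}q_{ij}x_i^j-x_1x_2x_3,\qquad\omega=\rd\zeta\wedge\rd x_1\wedge\rd x_2\wedge\rd x_3 .
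\]
The polynomial $f$ is the Landau--Ginzburg superpotential of the extended affine Weyl Frobenius manifold of the same type \cite{Rossi}. Integrating $e^{W/z}\zeta^{-\lambda/z}\omega$ along $\zeta$ leaves a constant multiple of
\[
\exp\Big(\frac\lambda z\log f\Big)\,\frac{\rd x_1\wedge\rd x_2\wedge\rd x_3}{f}.
\]
Thus the quantum $D$-module of $X$ is governed by $\lambda\log f$. The passage from $f$ to $\log f$ is Dubrovin's duality \cite{Dub04}, in agreement with \cite{BMS}.
\end{example}

\end{document}
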